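\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\e}{\epsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathcal B}

\title{Morse numbers of manifolds with a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed Riemannian $n$-manifold with sectional curvature $\ge-1$ and diameter $\le D$ admits a Morse function with at most $n^{Cn}e^{(n-1)D}$ critical points, where $C$ is an absolute constant. No bound on the volume is assumed. In particular, the total Betti number of a nonnegatively curved $n$-manifold is at most $\exp(Cn\log n)$. This is within a logarithmic factor, in the exponent, of the value $2^n$ conjectured by Gromov.
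\end{abstract}
\maketitle

\section{Introduction}

In this paper we bound the number of handles needed to build a closed manifold with a lower curvature bound. The bound holds for arbitrarily collapsed manifolds, and its logarithm is nearly linear in the dimension.

We begin with some background. For $n\ge2$ and $D>0$, let $\mathcal M(n,D)$ be the class of closed connected Riemannian $n$-manifolds with sectional curvature $\ge-1$ and diameter $\le D$. Extending an argument of Cheeger \cite{Ch}, Grove and Petersen \cite{GP} proved that a lower volume bound leaves only finitely many homotopy types in this class. Their key estimate says that two nearby points always form a definitely obtuse angle with some third point. Mitsuishi and Yamaguchi \cite{MY} required the third point to be far away, and called the resulting excess over $\pi/2$ the \emph{obtuse constant}. They proved that it is bounded below in terms of the volume, and that it tends to zero with the normalized volume. Collapsed manifolds therefore always contain pairs of points which are not definitely obtuse.

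The basic result which survives collapse is Gromov's theorem \cite{G}: the total Betti number is bounded on $\mathcal M(n,D)$. Gromov conjectured that the optimal bound in nonnegative curvature is $2^n$, the value for the torus. Abresch \cite{A} refined the proof and obtained $\exp(O(n^3))$, which is the best bound known to us. Weiss \cite{W} showed that manifolds in $\mathcal M(n,D)$ are dominated by CW complexes with boundedly many cells.

Let $\mu(M)$ be the \emph{Morse number} of $M$, that is, the least number of critical points of a Morse function on $M$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that
\[
\mu(M)\le n^{Cn}e^{(n-1)D}
\]
for every $M\in\mathcal M(n,D)$.
\end{theorem}

For simply connected manifolds of dimension $\ge6$, a bound on $\mu(M)$ follows from Gromov's theorem and a theorem of Smale \cite{S}. For general $M$ we know of no earlier bound depending only on $n$ and $D$. Morse theory gives the following consequence.

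\begin{corollary}\label{cor:cells}
Every $M\in\mathcal M(n,D)$ has a handle decomposition with at most $n^{Cn}e^{(n-1)D}$ handles. The same number bounds the total Betti number of $M$ over every field, and the number of generators and relations in some presentation of $\pi_1(M)$.
\end{corollary}

Rescaling the metric, and using the soul theorem \cite{CG} in the noncompact case, we obtain

\begin{corollary}\label{cor:nonneg}
A complete connected $n$-manifold of nonnegative sectional curvature is homotopy equivalent to a CW complex with at most $n^{Cn}$ cells. In particular, over every field,
\[
\sum_i b_i(M)\le\exp(Cn\log n).
\]
\end{corollary}

The torus shows that the exponent in Corollary \ref{cor:nonneg} is optimal up to the factor $\log n$. We do not remove this factor. The rate of growth in $D$ is optimal for $n=2$, because there are hyperbolic surfaces of genus $k$ and diameter $(1+o(1))\log k$ \cite{BCP}.

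The proof does not use Gromov's covering induction. We take a random positive combination of polynomially many semiconcave functions, built from distance functions. The expected number of its critical points is the volume of the projection of a certain manifold to the space of coefficients. We compare this projection with a second one, obtained by shifting $O(n)$ of the coefficients. Two points in a fiber of the second projection form a non-obtuse pair, so this projection need not be injective. The geometric point is that its fibers are nevertheless small: $k$ mutually non-obtuse points multiply a packing number by $k/4$, and that packing number never exceeds $n^{Cn}$.

Several ingredients come from earlier work. The second projection is modelled on Minty's parametrization of monotone relations \cite{Mi}. Counting almost orthogonal directions at different scales goes back to \cite{G,A}, and our scale functions are related to Perelman's widths \cite{P} and to a construction of Zolotov \cite{Z}. The partitions come from \cite{GKL,MPX}. The determinant argument in Section \ref{sec:shift} and the leave-one-out argument in Section \ref{sec:proof} are standard devices in statistics.

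The paper is organized as follows. Section \ref{sec:prelim} contains preliminaries. The packing estimate for non-obtuse sets is proved in Section \ref{sec:pack}, and the functions are constructed in Section \ref{sec:constr}. In Section \ref{sec:shift} we introduce the second projection, and in Section \ref{sec:fiber} we bound its fibers. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Fix $M\in\mathcal M(n,D)$, with metric tensor $g$ and distance $|x,y|$. Balls $B(x,r)$ are closed, and a set is \emph{$r$-separated} if its distinct points are at distance $\ge r$. We write $\log_xy$ for the initial velocity of a minimal geodesic $[0,1]\to M$ from $x$ to $y$. Traces and determinants of bilinear forms are taken with respect to $g$. For a covector $\alpha$, we write $\alpha^2=\alpha\otimes\alpha$. The letter $C$ denotes absolute constants, which may change from line to line. Put
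\[
\theta:=1/(200n^2).
\]

\subsection{Comparison}
For $p,q\ne x$, let
\[
\cos(p,x,q):=\frac{|x,p|^2+|x,q|^2-|p,q|^2}{2|x,p||x,q|}.
\]
Suppose that $|x,p|,|x,q|\le R\le1$, and let $p',q'\ne x$ lie on minimal geodesics from $x$ to $p,q$. The Euclidean comparison angle at $x$ exceeds the hyperbolic one by at most the area of the hyperbolic comparison triangle. This area is at most $|x,p||x,q|$. Hence Toponogov's theorem gives
\begin{equation}\label{eq:slide}
\cos(p',x,q')\le\cos(p,x,q)+|x,p||x,q|.
\end{equation}
The same upper bound holds for the cosine of the actual angle. If $|x,p'|=\tau|x,p|$ and $|x,q'|=\tau|x,q|$, then
\begin{equation}\label{eq:contract}
|p',q'|\ge\frac{\tau|p,q|}{1+R^2},\qquad
|\log_xp-\log_xq|\ge\frac{|p,q|}{1+R^2}.
\end{equation}
Indeed, the radial homothety of the hyperbolic plane which expands a disc of radius $\tau R$ to a disc of radius $R$ has Lipschitz constant at most $\sinh R/(\tau R)$.

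We also have $\Hess|p,\cdot|^2\le3g$ on $B(p,1)$ in the barrier sense. By the Bishop--Gromov inequality, an $\e R$-separated subset of a ball of radius $R\le1$ has at most $(C/\e)^n$ points for $\e\le1$. For the same reason, $M$ is a union of at most $n^{Cn}e^{(n-1)D}$ sets of diameter $\le\theta$.

\subsection{Partitions}

\begin{lemma}\label{lem:part}
There is an absolute integer $C_0$ with the following property. For every $0<\Delta\le1/2$, there are $C_0n^2$ finite partitions of $M$ into sets of diameter $\le\Delta$ such that every ball of radius $\Delta/(C_0n)$ lies in a member of one of them.
\end{lemma}

\begin{proof}
Let $Y$ be a maximal $\Delta/8$-separated set. Take independent exponential random variables $a_y$, $y\in Y$, of rate $\lambda=C'n/\Delta$, where $C'$ is a large absolute constant. Assign $x$ to the point $y$ maximizing $\min(a_y,\Delta/8)-|x,y|$, breaking ties by a fixed order. Then $|x,y|\le\Delta/4$.

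Put $h=1/(8\lambda)$. The assignment on $B(x,h)$ depends only on the at most $C^n$ points of $Y\cap B(x,\Delta/2)$. With probability $\ge3/4$, none of their variables exceeds $\Delta/8$. By the memoryless property, the largest of their numbers $a_y-|x,y|$ exceeds the others by more than $2h$ with probability $\ge e^{-2\lambda h}\ge3/4$. Thus $B(x,h)$ lies in one member of the partition with probability $\ge1/2$.

Take $C_0n^2$ independent partitions, and let $x$ run over a maximal $h/2$-separated set. The event that every partition cuts $B(x,h)$ has probability $\le2^{-C_0n^2}$. It is independent of the collection of all but $(Cn)^n$ of the other such events. For large $C_0$, the Lov\'asz local lemma \cite{AS} shows that all these events can be avoided. Every ball of radius $h/2$ then lies in a member of some partition.
\end{proof}

\subsection{Counting critical points}\label{ss:count}
Let $u_1,\dots,u_N$ be smooth functions such that $G:=\sum_c du_c^2$ is positive definite. For $v\in\mathbb R^N$ put $f_v:=\sum_cv_cu_c$. The set
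\[
\Sigma:=\{(x,v)\mid df_v(x)=0\}
\]
is a vector bundle over $M$, whose fibers $\Sigma_x\subset\mathbb R^N$ have dimension $N-n$. We give it the measure $(\det G)^{-1/2}\,d\mathcal H^{N-n}(v)\,d\mathrm{vol}(x)$.

The projection $(x,v)\mapsto v$ has Jacobian $|\det\Hess f_v|$. Together with the area formula, this is the Kac--Rice formula \cite{AW}. More generally, if $A$ is a smooth $\mathbb R^N$-valued map on an open subset of $M$, then $(x,v)\mapsto v+A(x)$ has Jacobian
\begin{equation}\label{eq:jac}
\Bigl|\det\Bigl(\Hess f_v-\sum_cdA_c\otimes du_c\Bigr)\Bigr|.
\end{equation}
To see this, substitute $y=v+A(x)$ and apply the Kac--Rice formula to the zeros of the $1$-form $\sum_c(y_c-A_c)\,du_c$. By Sard's theorem, $f_v$ is a Morse function for almost every $v$.

\section{Non-obtuse sets and packing numbers}\label{sec:pack}

A \emph{barycenter} of $z_1,\dots,z_T$ is a global minimum point $b$ of $\sum_ka_k|\cdot,z_k|^2$, for some weights $a_k\ge0$ with sum $1$. Suppose that all $z_k$ lie in $B(x,d)$. Then $\sum a_k|b,z_k|^2\le d^2$, and so $|x,b|\le2d$. The first variation formula gives $\sum a_k\log_bz_k=0$. Hence every smooth function $u$ with $\Hess u\le g$ satisfies
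\begin{equation}\label{eq:bary}
u(b)\ge\sum_ka_ku(z_k)-d^2/2.
\end{equation}

The next lemma replaces a set which may be exponentially large by barycenters of polynomially many of its points.

\begin{lemma}\label{lem:bary}
There is an absolute integer $C_1$ such that the following holds with $T:=C_1n^2$ and $\beta:=1/(4800n^2T)$. Let $d\le\theta$, and let $Z\subset B(x,d)$ be nonempty and $d/(2n)$-separated. Then there are $z_1,\dots,z_T\in Z$ and a $\beta d$-separated set $\B$ of barycenters of $z_1,\dots,z_T$ with $\#\B\ge\#Z/2$.
\end{lemma}

\begin{proof}
Let $k$ be the least nonnegative integer with $\#Z<2(50n)^k$. Put $h=d/(16n)$. Choose a $\beta d$-dense subset $Y$ of $B(x,2d)$ with at most $(C/\beta)^n$ points.

Fix $y\in Y$. The vectors $\log_yz$, $z\in Z$, have length $\le3d$, and they are $4h$-separated by \eqref{eq:contract}. Projecting to a $j$-dimensional subspace, we see that at most $(50n)^j$ of them lie within distance $h$ of that subspace. Therefore $k\le n$. Moreover, if $j<k$, at least half of the vectors lie at distance $>h$ from the subspace.

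Choose $z_1,\dots,z_T\in Z$ independently and uniformly. Go through the vectors $\log_yz_l$ in order, and keep a vector if it is at distance $>h$ from the span of those already kept. The probability of keeping fewer than $k$ vectors is at most $e^{-T/8}$, by Hoeffding's inequality. For large $C_1$ we have $(C/\beta)^ne^{-T/8}<1$. We may thus fix the $z_l$ so that at least $k$ vectors are kept for every $y\in Y$.

For nonzero $a\in[0,1]^T$, choose a minimum point $b(a)$ of the function $F=\sum a_l|\cdot,z_l|^2/\sum a_l$. Suppose that $|y,b(a)|\le2\beta d$, and put $\zeta=\sum a_l\log_yz_l/\sum a_l$. The Hessian bound gives
\[
F(b(a))\le F(\exp_y(2\zeta/3))\le F(y)-\tfrac23|\zeta|^2
\le F(b(a))+6\beta^2d^2-\tfrac23|\zeta|^2.
\]
Hence $|\sum a_l\log_yz_l|\le3\beta dT$. For fixed $y$, the set of $a$ satisfying this inequality has measure at most
\[
(6\beta dT/h)^k=(50n)^{-k}.
\]
This follows by taking components along the Gram--Schmidt basis of $k$ kept vectors, starting with the last one.

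Let $\B$ be a maximal $\beta d$-separated subset of $\{b(a)\}$. Each of its points is within $\beta d$ of $Y$. So $\#\B$ sets of the above kind cover all nonzero $a\in[0,1]^T$, and $\#\B\ge(50n)^k>\#Z/2$.
\end{proof}

Put $L:=16(100n/\beta)^2$. Condition \eqref{eq:nonobt} below says that the points of $\B$ form no definitely obtuse angle with the distant points of $\W$.

\begin{lemma}\label{lem:pack}
Let $R\le\theta$, $d\le R/(400n)$ and $L'\ge L$. Let $\W\subset B(x,(1+\theta)R)$ be $R/L'$-separated, and let $\B\subset B(x,2d)$ be $\beta d$-separated. Suppose that
\begin{equation}\label{eq:nonobt}
\bigl||w,b|^2-|w,x|^2\bigr|\le\frac{\beta^2Rd}{800n}\qquad(w\in\W,\ b\in\B).
\end{equation}
Then for every $0<R'\le d$, the ball $B(x,(1-\theta)R')$ contains an $R'/((1+1/n)L')$-separated set of $\#\W\cdot\#\B$ points.
\end{lemma}

\begin{proof}
Put $r=100nd$ and $\tau=r/R\le1/4$. Let $y(b,w)$ be the point at distance $\tau|b,w|$ from $b$ on a minimal geodesic from $b$ to $w$. All these points lie in $B(x,(1+1/(30n))r)$. By \eqref{eq:contract}, for fixed $b$ they are $r/((1+4R^2)L')$-separated.

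Let $b\ne b'$, and put $S=|b',\cdot|^2-|b,\cdot|^2$. For $y=y(b,w)$, apply \eqref{eq:slide} at the vertex $b$ and multiply by $2|b,y||b,b'|$. Together with \eqref{eq:nonobt}, this gives
\[
S(y)\ge(1-\tau-2\tau|b,w|^2)|b,b'|^2+\tau S(w)\ge\beta^2d^2/4.
\]
The same inequality holds trivially if $w=b$. By symmetry, $S(y')\le-\beta^2d^2/4$ for $y'=y(b',w')$. Since $S(y)-S(y')\le8r|y,y'|$, we obtain
\[
|y,y'|\ge\beta^2d^2/(16r)=r/L.
\]
Thus the whole collection is $r/((1+4R^2)L')$-separated. Contract it towards $x$ by the factor $(1-\theta)R'/((1+1/(30n))r)$. The conclusion follows from \eqref{eq:contract}, because
\[
(1-\theta)^{-1}(1+1/(30n))(1+4\theta^2)^2\le1+1/n.\qedhere
\]
\end{proof}

\section{Construction of the functions}\label{sec:constr}

\begin{definition}[Numerical constants]
Put
\[
\delta:=1/(2T+2),\qquad L_j:=(1+1/n)^jL,\qquad \Gamma:=2C_0n^2(3n+1)^2.
\]
Let $C_2$ be a large absolute integer, to be fixed in Section \ref{sec:proof}, and put
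\[
t:=C_2n^5,\qquad q:=400nt\Gamma(\Gamma+1),\qquad Q:=(qt+1)\Gamma.
\]
Then $C_2n^{11}\le Q\le n^{C'}$, where $C'$ depends only on $C_2$. Until Section \ref{sec:proof}, the constants $C$ do not depend on $C_2$. We may therefore assume that $Q$ exceeds any quantity of the form $Cn^{10}$.
\end{definition}

Fix a power of two $r_0<\theta$, so small that $M$ is almost Euclidean on the scale $r_0$ in the sense needed for \eqref{eq:span} below. None of our bounds will depend on $r_0$.

\subsection{Scales}
An \emph{$(\e,R)$-frame} at $y$ is a set of points $p_k$ at distance $R\le\theta$ from $y$ such that $\cos(p_k,y,p_l)\le\e$ for $k\ne l$. We use two elementary facts, for $0\le\e\le1/(3n)$.
\begin{enumerate}
\item[(F1)] If $|x,y|\le\theta R$, the points of such a frame satisfy $\cos(p_k,x,p_l)\le\e+4\theta$. This follows directly from the definition of $\cos(\cdot,\cdot,\cdot)$.
\item[(F2)] Suppose that points at distances in $[r,2\theta]$ from $x$ have pairwise cosines $\le\e$ at $x$, where $r\le\theta$. Sliding them towards $x$ gives an $(\e+\theta,r)$-frame at $x$. This follows from \eqref{eq:slide}.
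\end{enumerate}

Put $\e_m:=10m\theta$. An $(\e_{3n+1},R)$-frame has at most $3n$ points. Indeed, by \eqref{eq:slide} the directions to its $m$ points are unit vectors with inner products $s_{kl}\le\e:=1/(3n)$ for $k\ne l$. Since $\sum s_{kl}\ge0$ and $\sum s_{kl}^2\ge m^2/n$, we have
\[
m^2(1/n-\e)\le\sum_{k,l}(s_{kl}-\e)(s_{kl}+1)\le2m.
\]

\begin{definition}[The scales $\sigma_m$]
For $1\le m\le3n+1$, let $\sigma_m(x)$ be the maximum of $r_0$ and all numbers $R-|x,y|/\theta$, where there is an $(\e_m,R)$-frame of $m$ points at $y$.
\end{definition}

The maximum exists by compactness. Each $\sigma_m$ is $1/\theta$-Lipschitz, takes values in $[r_0,\theta]$, and $\sigma_{3n+1}\equiv r_0$. If $\sigma_m(x)>r_0$, then (F1) and (F2) give an $(\e_m+5\theta,r)$-frame of $m$ points at $x$ for every $r\le\sigma_m(x)$.

\subsection{Cells}
Let $s$ be one of the functions $\sigma_m$ or $Q^{-12}\sigma_m$. For each power of two $r\le\theta$, fix partitions as in Lemma \ref{lem:part} with $\Delta=\theta r/4$. A member $P$ of one of them is a \emph{cell of scale $r$} for $s$ if it contains a point $x_P$ with $r\le s(x_P)<2r$. Fix such a point. On $P$ we have $3r/4\le s\le9r/4$.

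The \emph{color} of $P$ consists of the number of its partition and the parity of $\log_2r$. There are $2C_0n^2$ colors, and cells of the same color are disjoint. Put $\varrho=\theta r/(8C_0n)$. For every $x$ there is a cell $P$ of scale $r$ with
\[
r\le s(x)<2r,\qquad B(x,2\varrho)\subset P.
\]
We call it a \emph{cell at $x$}. Note that $\varrho\ge r/Q$.

Fix a smooth nondecreasing function $h$ which equals $0$ on $(-\infty,1/4]$ and $1$ on $[1,\infty)$. For a cell $P$ of scale $r$ and a point $p\in B(x_P,r)$, consider
\[
\Lambda^{-2}\,h\bigl(\dist(\cdot,M\setminus P)/\varrho\bigr)\,\bigl(|p,\cdot|^2+r^2\bigr).
\]
The factor $h(\cdots)$ is understood to be $1$ if $P=M$. It is $C/\varrho$-Lipschitz and has Hessian $\le C\varrho^{-2}g$ in the barrier sense. We can therefore fix $\Lambda=Cn^3$ so that the product has Hessian $\le g/2$.

We smooth this product by Riemannian convolution \cite{GW}. The convolutions converge uniformly, and in $C^1$ on compact subsets of any open set where the function is smooth. They preserve upper Hessian bounds up to an arbitrarily small error. We obtain a smooth function $\psi_{P,p}\ge0$, supported in the interior of $P$, with $\Hess\psi_{P,p}\le g$. If $P$ is a cell at $x$, we may assume that on $B(x,\varrho)$
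\begin{equation}\label{eq:bump}
\bigl|\psi_{P,p}-\Lambda^{-2}(|p,\cdot|^2+r^2)\bigr|\le r_0^2Q^{-40},\qquad
r/Q\le\sqrt{\psi_{P,p}}\le r.
\end{equation}

\subsection{Basic functions}
Let $m\le3n$. For each cell $P$ for $\sigma_m$ with $\sigma_m(x_P)>r_0$, choose an $(\e_m+5\theta,r)$-frame $p_1(P),\dots,p_m(P)$ at $x_P$, where $r$ is the scale of $P$. For each cell $P$ for $\sigma_{3n+1}$, put $p_l(P)=\exp_{x_P}(r_0e_l)$, where $e_1,\dots,e_n$ is an orthonormal basis.

The \emph{basic functions} are the sums $\sum_P\psi_{P,p_l(P)}$, where $m$ and $l$ are fixed and $P$ runs over these cells of a fixed color. There are at most $\Gamma$ of them. If $r_0$ is small and the smoothing is fine enough, those with $m=3n+1$ have the following property. For every $x$ and $\xi\in T_xM$, one of them satisfies
\begin{equation}\label{eq:span}
\sqrt{u(x)}\ge r_0/Q,\qquad |du(\xi)|\ge\sqrt{u(x)}\,|\xi|/Q.
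\end{equation}

\subsection{Random functions}
For a cell $P$ of scale $r$ for $Q^{-12}\sigma_m$ and for $1\le j\le3n+1$, let $\W_{P,j}$ be an $r/L_j$-separated subset of $B(x_P,r)$ of the largest possible cardinality.

A \emph{type} consists of $m$, $j$ and a color. There are $\Gamma$ types. A \emph{random function} of a given type is the sum $\sum_P\psi_{P,w_P}$ over the cells of that color for $Q^{-12}\sigma_m$, where the points $w_P\in\W_{P,j}$ are independent and uniformly distributed. A \emph{block} consists of $t$ independent random functions of each type.

\begin{definition}[Families]
A \emph{family} $\U=(u_1,\dots,u_N)$ consists of the basic functions and the members of $q$ or $q-1$ blocks, with any outcome of the random choices.

A covector $\alpha$ at $x$ is \emph{dominated} by the type $\gamma$ if $\alpha^2\le\sum du_c^2$, where the sum runs over the members of $\U$ of type $\gamma$. The point $x$ is \emph{good} for $\U$ if, for every type $\gamma$, the differential at $x$ of a new random function of type $\gamma$ is dominated by $\gamma$ with probability $\ge1-\delta$.
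\end{definition}

We have $N\le Q$. Since cells of one color are disjoint, every member of a family satisfies $u_c\ge0$ and $\Hess u_c\le g$. These two inequalities imply
\begin{equation}\label{eq:sqrt}
|du_c|^2\le2u_c,
\end{equation}
so $\sqrt{u_c}$ is $1/\sqrt2$-Lipschitz. By \eqref{eq:span}, the form $G=\sum du_c^2$ is positive definite. Put
\[
\Phi_c:=g-\Hess u_c\ge0,\qquad \Phi:=\sum_c\Phi_c,\qquad
\rho_\U:=\frac{\det(Qg+\Phi)}{(\det G)^{1/2}}.
\]
Let $X_\e(\U)$ be the set of points which are critical for some $f_v$ with $|v-\mathbf 1|\le\e$. Here $\mathbf 1=(1,\dots,1)$, and the norm is Euclidean.

\begin{lemma}\label{lem:mass}
Every family satisfies $\mu(M)\le Q^{Cn}\int_{X_{1/8}(\U)}\rho_\U$.
\end{lemma}

\begin{proof}
Take $v$ uniformly distributed in the ball $|v-\mathbf 1|\le1/8$. We have $\pm\Hess f_v\le\sum v_c(g+\Phi_c)$, and hence $|\det\Hess f_v|\le2^n\det(Qg+\Phi)$. A section of the ball of codimension $n$ has volume at most $(8\sqrt Q)^n$ times the volume of the ball. So the right hand side bounds the expected number of critical points, by Subsection \ref{ss:count}.
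\end{proof}

\section{The shifted projection}\label{sec:shift}

Fix a family $\U$. For each $x$ we select a set $I(x)$ of indices as follows. Consider the indices with $u_c(x)>0$, in order of decreasing $u_c(x)$, and put $\alpha_c=du_c/\sqrt{u_c}$ at $x$. Select $c$ unless
\begin{equation}\label{eq:select}
\alpha_c^2\le Q\Bigl(Q^{-20}g+\sum_{c'\text{ selected before }c}\alpha_{c'}^2\Bigr).
\end{equation}
Each selection multiplies the determinant of the form in parentheses by more than $Q$. By \eqref{eq:sqrt}, this determinant stays between $Q^{-20n}$ and $(3Q)^n$. Hence $\#I(x)\le22n$. From \eqref{eq:span} and \eqref{eq:select} we also obtain
\begin{equation}\label{eq:coerc}
\sum_{c\in I(x)}\alpha_c^2\ge\tfrac12Q^{-3}g.
\end{equation}

\begin{definition}[Labels and fibers]
The \emph{label} of $x$ consists of $I(x)$ and the residues of $\lfloor Q^{30}\log u_c(x)\rfloor$ modulo $Q^{30}$ for $c\in I(x)$. There are at most $Q^{Cn}$ labels. Define a Borel map $A:M\to\mathbb R^N$ by
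\[
A_c(x):=Q^{-10}\bigl(Q^{30}\log u_c(x)-\lfloor Q^{30}\log u_c(x)\rfloor\bigr)
\]
for $c\in I(x)$, and by $A_c(x):=0$ otherwise.

Given a label and $y\in\mathbb R^N$, the corresponding \emph{fiber} is the set of points $x$ with that label such that $v(x):=y-A(x)$ lies in $[1/2,3/2]^N$ and $x$ is critical for $f_{v(x)}$.
\end{definition}

\begin{proposition}\label{prop:area}
Let $X\subset X_{1/4}(\U)$ be a Borel set which meets every fiber in at most $k$ points. Then $\int_X\rho_\U\le Q^{Cn}k$.
\end{proposition}

\begin{proof}
Let $\phi$ be the Gaussian density on $\mathbb R^N$ with mean $\mathbf 1$ and covariance $s^2\,\mathrm{Id}$, where $s^{-2}=32\log(4Q)$. Write $\square=[1/2,3/2]^N$.

For $x\in X$, the subspace $\Sigma_x$ passes within $1/4$ of $\mathbf 1$. So the integral of $\phi$ over $\Sigma_x$ is at least $e^{-1/(32s^2)}=1/(4Q)$. Under the conditional distribution on $\Sigma_x$, each coordinate is Gaussian with mean in $[3/4,5/4]$ and variance $\le s^2$. It leaves $[1/2,3/2]$ with probability at most $1/(2Q)$. Therefore
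\begin{equation}\label{eq:slice}
\int_{\Sigma_x\cap\square}\phi\,d\mathcal H^{N-n}\ge1/(8Q).
\end{equation}
Since $\sum_c|A_c|\le Q^{-9}$, we also have $\phi(v)\le e\,\phi(v+A(x))$ for $v\in\square$.

Divide $M$ into countably many Borel sets on which $I(x)$ and the integer parts defining $A$ are constant. On each of them, $A$ is the restriction of a smooth map with $dA_c=Q^{20}du_c/u_c$ for $c\in I(x)$. For $v\in\square$, \eqref{eq:coerc} gives
\[
\sum_cdA_c\otimes du_c-\Hess f_v
\ge2Qg-\sum_cv_c(g-\Phi_c)\ge\tfrac12(Qg+\Phi).
\]
Thus the Jacobian \eqref{eq:jac} is at least $2^{-n}\det(Qg+\Phi)$.

Let $X'$ be the part of $X$ with a given label. By \eqref{eq:slice} and the area formula for $(x,v)\mapsto v+A(x)$,
\[
\int_{X'}\rho_\U\le8Q\cdot2^ne\int_{\mathb R^N}k\,\phi(y)\,dy=8Q\cdot2^nek.
\]
Summing over the labels completes the proof.
\end{proof}

We next show that two points of a fiber form a non-obtuse pair for every function whose scale is large compared with their distance.

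\begin{lemma}\label{lem:flat}
Let $x\ne z$ lie in one fiber. Put $v=v(x)$, $\xi=\log_xz$ and $d=|x,z|$. Then
\begin{equation}\label{eq:top}
f_v(z)\ge f_v(x)-2Qd^2.
\end{equation}
Moreover,\begin{equation}\label{eq:flat}
\max\bigl\{|du_c(\xi)|,\ |u_c(z)-u_c(x)|\bigr\}\le Q^{-7}\sqrt{u_c(x)}\,d
\end{equation}
for every index $c$ with $\sqrt{u_c(x)}\ge Q^{10}d$.
\end{lemma}

\begin{proof}
Let $\Delta$ denote the value at $z$ minus the value at $x$. Put $v'=v(z)$, so that $v-v'=\Delta A$. Since $\Hess u_c\le g$, the numbers
\[
b_c:=du_c(\xi)+d^2/2-\Delta u_c,\qquad
b_c':=du_c(\log_zx)+d^2/2+\Delta u_c
\]
are nonnegative. The criticality of $x$ and $z$ gives
\begin{equation}\label{eq:minty}
\sum_c(v_cb_c+v_c'b_c')+\sum_{c\in I(x)}\Delta A_c\,\Delta u_c
=\frac{d^2}2\sum_c(v_c+v_c')\le\frac32Qd^2.
\end{equation}

Let $c\in I(x)$. The labels agree, so $\Delta\log u_c=Q^{-20}\Delta A_c+j_c$ for an integer $j_c$. If $j_c=0$, then
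\[
\Delta A_c\,\Delta u_c=Q^{20}\,\Delta\log u_c\,\Delta u_c\ge4Q^{20}(\Delta\sqrt{u_c})^2.
\]
If $j_c\ne0$, then $|\Delta\log u_c|\ge1/2$. By \eqref{eq:sqrt}, both values of $u_c$ are then at most $13d^2$, and so $|\Delta A_c\,\Delta u_c|\le13Q^{-10}d^2$. Hence \eqref{eq:minty} yields
\[
\sum_cv_cb_c+4Q^{20}\sum_{c\in I(x),\ j_c=0}(\Delta\sqrt{u_c})^2\le2Qd^2.
\]
This implies \eqref{eq:top}. It also shows that
\begin{equation}\label{eq:affine}
|\Delta u_c-du_c(\xi)|\le5Qd^2\qquad\text{for all }c.
\end{equation}

Suppose that $c\in I(x)$ and $\sqrt{u_c(x)}\ge Q^{10}d$. Then $j_c=0$, and
\[
|\alpha_c(\xi)|\le3|\Delta\sqrt{u_c}|+5Q^{-9}d\le8Q^{-9}d.
\]
For an unselected $c$ with $\sqrt{u_c(x)}\ge Q^{10}d$, this estimate applies to every index selected before $c$. So \eqref{eq:select} gives $|\alpha_c(\xi)|\le9Q^{-8}d$. Together with \eqref{eq:affine}, these bounds prove \eqref{eq:flat}.
\end{proof}

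\section{The size of a fiber}\label{sec:fiber}

The goal of this section is the following estimate.

\begin{proposition}\label{prop:fiber}
A fiber contains at most $Q^{Cn^2}e^{(n-1)D}$ points, and at most $Q^{Cn}e^{(n-1)D}$ good points.
\end{proposition}

First we show that distances within a fiber occur only near the scales $\sigma_m$.

\begin{lemma}\label{lem:window}
If $x\ne z$ lie in one fiber and $d=|x,z|\le\theta$, then $Q^{-12}\sigma_m(x)\le d\le\sigma_m(x)$ for some $m$.
\end{lemma}

\begin{proof}
We have $\sigma_1(x)\ge d$. Let $m$ be the largest index with $\sigma_m(x)\ge d$, and suppose that $d<Q^{-12}\sigma_m(x)$. If $m=3n+1$, then \eqref{eq:span} contradicts \eqref{eq:flat}.

Otherwise $d>r_0$. Let $P$ be a cell at $x$ for $\sigma_m$, of scale $r$. Then $d<2Q^{-12}r\le\varrho$ and $\sigma_m(x_P)>r_0$. By (F1), the points $p_l=p_l(P)$ have pairwise cosines $\le\e_m+9\theta$ at $x$.

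If $\cos(p_l,x,z)\le\e_m+9\theta$ for all $l$, then (F2) gives an $(\e_{m+1},d)$-frame of $m+1$ points at $x$. This contradicts the maximality of $m$. So some $p_l$ satisfies $\cos(p_l,x,z)>19\theta$, and hence
\[
|p_l,z|^2-|p_l,x|^2\le-10\theta rd.
\]
By \eqref{eq:bump}, the corresponding basic function has $|u(z)-u(x)|\ge Q^{-3}rd$ and $Q^{10}d\le\sqrt{u(x)}\le r$. This contradicts \eqref{eq:flat}.
\end{proof}

Next we verify the hypothesis of Lemma \ref{lem:pack} for good points.

\begin{lemma}\label{lem:gain}
Let $\{x\}\cup Z$ consist of good points of one fiber, where $Z\subset B(x,d)$ is nonempty and $d/(2n)$-separated. Let $P,P'$ be cells at $x$ for $Q^{-12}\sigma_m$ and $Q^{-12}\sigma_{m'}$, of scales $R$ and $R'$. If $R'\le d\le Q^{-12}R$ and $j\le3n$, then
\[
\#\W_{P',j+1}\ge\tfrac14\,\#Z\cdot\#\W_{P,j}.
\]
\end{lemma}

\begin{proof}
Take $z_1,\dots,z_T$ and $\B$ from Lemma \ref{lem:bary}. Let $\gamma$ be the type given by $m$, $j$ and the color of $P$. All the points $x$, $z_k$ and $b\in\B$ lie in $B(x,\varrho)$, where \eqref{eq:bump} holds for the cell $P$.

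Write $\psi_w=\psi_{P,w}$. Let $\W$ be the set of $w\in\W_{P,j}$ such that $d\psi_w$ is dominated by $\gamma$ at each of the $T+1$ good points $x,z_1,\dots,z_T$. Since $(T+1)\delta=1/2$, we have $\#\W\ge\#\W_{P,j}/2$. Fix $w\in\W$ and $b\in\B$, and let $a_k$ be the weights of $b$.

We first bound $\psi_w(b)$ from below. By \eqref{eq:bump} and \eqref{eq:flat}, every member $u_c$ of type $\gamma$ satisfies
\begin{equation}\label{eq:typeflat}
|du_c(\log_{z_k}x)|\le Q^{-7}Rd,\qquad |u_c(z_k)-u_c(x)|\le Q^{-7}Rd.
\end{equation}
Domination at $z_k$ gives $|d\psi_w(\log_{z_k}x)|\le Q^{-6}Rd$. Hence
\[
\psi_w(x)\le\psi_w(z_k)+Q^{-6}Rd+d^2/2,
\]
and \eqref{eq:bary} yields
\begin{equation}\label{eq:low}
\psi_w(b)\ge\psi_w(x)-2Q^{-6}Rd.
\end{equation}

For the upper bound, put $v=v(x)$ and $\xi=\log_xb$. For every index $c$, the numbers
\begin{align*}
e_c&:=u_c(b)-\sum_ka_ku_c(z_k)+d^2/2,\\
e_c'&:=du_c(\xi)+|\xi|^2/2-u_c(b)+u_c(x)
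\end{align*}
are nonnegative. Since $df_v(x)=0$ and $|\xi|\le2d$, inequality \eqref{eq:top} gives
\[
\sum_cv_c(e_c+e_c')
=f_v(x)-\sum_ka_kf_v(z_k)+\frac{d^2+|\xi|^2}2\sum_cv_c\le6Qd^2.
\]
Thus $e_c+e_c'\le12Qd^2$ for each $c$. For $c$ of type $\gamma$, this and \eqref{eq:typeflat} imply
\[
|du_c(\xi)|\le Q^{-7}Rd+15Qd^2\le2Q^{-7}Rd.
\]
Domination at $x$ now gives
\begin{equation}\label{eq:up}
\psi_w(b)\le\psi_w(x)+d\psi_w(\xi)+2d^2\le\psi_w(x)+2Q^{-6}Rd.
\end{equation}

Note that $R,d\ge R'\ge Q^{-12}r_0/2$, so the smoothing error in \eqref{eq:bump} is at most $Q^{-6}Rd$. From \eqref{eq:low} and \eqref{eq:up} we obtain
\[
\bigl||w,b|^2-|w,x|^2\bigr|\le4\Lambda^2Q^{-6}Rd\le\beta^2Rd/(800n).
\]
Lemma \ref{lem:pack} applies with $L'=L_j$. It gives an $R'/L_{j+1}$-separated set of $\#\W\cdot\#\B$ points in $B(x,(1-\theta)R')\subset B(x_{P'},R')$. The maximality of $\W_{P',j+1}$ proves the lemma.
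\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fiber}]
The manifold is a union of at most $n^{Cn}e^{(n-1)D}$ sets of diameter $\le\theta$. So it suffices to show that a finite nonempty subset $F$ of a fiber with diameter $\le\theta$ has at most $Q^{Cn^2}$ points, and at most $Q^{Cn}$ points if all its points are good.

Put $d_i=\theta n^{-i}$ and $F_0=F$. Given $F_i$ of diameter $\le d_i$, let $Z_i$ be a maximal $d_i/(2n)$-separated subset of $F_i$. Let $F_{i+1}$ be a largest one among the sets $F_i\cap B(z,d_i/(2n))$ with $z\in Z_i$. Eventually $F_i$ is a single point $x$. Then
\[
Z_i\subset B(x,d_i),\qquad \#Z_i\le(Cn)^n,\qquad \#F\le\prod_i\#Z_i.
\]

Call $i$ \emph{active} if $\#Z_i\ge2$. In that case some $z\in Z_i$ has $d_i/(4n)\le|x,z|\le d_i$. By Lemma \ref{lem:window}, there is an index $m(i)$ with
\begin{equation}\label{eq:active}
Q^{-12}\sigma_{m(i)}(x)\le d_i\le4n\,\sigma_{m(i)}(x).
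\end{equation}
Let $p$ be the least integer with $n^p\ge8nQ^{24}$, so that $p\le C\log Q/\log n$. By \eqref{eq:active}, distinct active indices in one residue class modulo $p$ have distinct values $m(i)$. So each class contains at most $3n+1$ active indices, and
\[
\#F\le(Cn)^{n(3n+1)p}\le Q^{Cn^2}.
\]

Now suppose that all points of $F$ are good. Let $i_1<\dots<i_l$ be the active indices in one residue class. Let $P_j$ be a cell at $x$ for $Q^{-12}\sigma_{m(i_j)}$, and let $R_j$ be its scale. By \eqref{eq:active} and the choice of $p$,
\[
R_{j+1}\le d_{i_{j+1}}\le Q^{-12}R_j.
\]
Lemma \ref{lem:gain} therefore gives
\[
\#\W_{P_{j+1},j+1}\ge\tfrac14\,\#Z_{i_{j+1}}\cdot\#\W_{P_j,j}\qquad(1\le j<l).
\]
Since $L_l\le CL\le n^C$, we have $\#\W_{P_l,l}\le n^{Cn}$. Hence
\[
\prod_{j=1}^l\#Z_{i_j}\le(Cn)^n\cdot4^{3n}\cdot\#\W_{P_l,l}\le n^{Cn}.
\]
Multiplying over the $p$ classes, we obtain $\#F\le Q^{Cn}$.
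\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By Propositions \ref{prop:area} and \ref{prop:fiber}, every family $\U$ satisfies
\begin{equation}\label{eq:two}
\int_{X_{1/4}(\U)}\rho_\U\le Q^{Cn^2}e^{(n-1)D},\qquad
\int_{X_{1/4}(\U)\cap\{\text{good}\}}\rho_\U\le Q^{Cn}e^{(n-1)D}.
\end{equation}
It remains to discard the points which are not good. This needs an argument, because the critical points depend on the random functions.

Let $\U$ be a family with $q$ blocks, and let $\U_i$ be obtained from it by deleting the $i$-th block. Let $Y_i$ be the set of points $x\in X_{1/4}(\U_i)$ at which the differential of every deleted function is dominated, in $\U_i$, by its type.

\begin{lemma}\label{lem:delete}
We have
\[
\int_{X_{1/8}(\U)}\rho_\U\le\frac{2^{n+1}}q\sum_{i=1}^q\int_{Y_i}\rho_{\U_i}.
\]
\end{lemma}

\begin{proof}
Fix $x\in X_{1/8}(\U)$. For each type $\gamma$, let $G_\gamma=\sum du_c^2$ at $x$, where the sum runs over the members of $\U$ of that type. For $c$ of type $\gamma$, put
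\[
\ell_c:=\operatorname{tr}(G_\gamma^{+}\,du_c^2),\qquad
h_c:=\operatorname{tr}\bigl((Qg+\Phi)^{-1}\Phi_c\bigr),
\]
where $G_\gamma^+$ is the pseudoinverse. Then $du_c^2\le\ell_cG_\gamma$ and $\Phi_c\le h_c(Qg+\Phi)$. Also $\sum\ell_c\le n\Gamma$ and $\sum h_c\le n$. Hence at least $q/2$ blocks satisfy
\[
\sum_{c\text{ in the block}}(\ell_c+h_c)\le\frac{2n(\Gamma+1)}q=\frac1{200t\Gamma}.
\]
Let the $i$-th block be one of them. It suffices to show that $x\in Y_i$ and $\rho_\U(x)\le2^n\rho_{\U_i}(x)$.

After the deletion, the form $Qg+\Phi$ is at least half of its former value, and $\det G$ has not increased. This gives the inequality for $\rho$.

Each $G_\gamma$ also keeps at least half of its value. So the differential of a deleted function $u_c$ is a linear combination of the remaining differentials of its type, with a coefficient vector of length at most $\sqrt{2\ell_c}\le1$. In particular it is dominated.

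Finally, choose $v$ with $|v-\mathbf 1|\le1/8$ and $df_v(x)=0$. Substitute the above linear combinations for the $t\Gamma$ deleted differentials. The vector of the remaining coefficients changes by at most
\[
\frac98\sum_{c\text{ deleted}}\sqrt{2\ell_c}
\le\frac98\Bigl(2t\Gamma\cdot\frac1{200t\Gamma}\Bigr)^{1/2}<\frac18.
\]
Thus $x\in X_{1/4}(\U_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose the $q$ blocks independently. The $i$-th block is independent of $\U_i$, and it contains $t$ independent functions of each type. Condition on $\U_i$. A point which is not good for $\U_i$ then belongs to $Y_i$ with probability at most $(1-\delta)^t$. By Fubini's theorem and \eqref{eq:two},
\[
\mathbb E\int_{Y_i}\rho_{\U_i}\le\bigl(Q^{Cn}+e^{-\delta t}Q^{Cn^2}\bigr)e^{(n-1)D}.
\]
Here $\delta t\ge C_2n^3/(4C_1)$ and $\log Q\le C\log(C_2n)$, and the constants $C$ do not depend on $C_2$. We now fix the absolute constant $C_2$ so large that $e^{-\delta t}Q^{Cn^2}\le1$ for all $n\ge2$.

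Lemmas \ref{lem:mass} and \ref{lem:delete} give $\mu(M)\le Q^{Cn}e^{(n-1)D}$. Since $Q$ is bounded by an absolute power of $n$, the proof is complete.
\end{proof}

The factor $\log n$ in the exponent comes from the polynomial losses in the labels, in the selection of scales and in the packing estimate. Smoothness of $M$ is used in the counting formula of Subsection \ref{ss:count}. We leave the following questions open.

\begin{problem}
Is $\mu(M)\le C^n$ for every closed $n$-manifold $M$ of nonnegative sectional curvature? Does the bound in Corollary \ref{cor:nonneg} hold for Alexandrov spaces?
\end{problem}

\end{document}
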